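\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\fro}[1]{\Vert #1\Vert_{\mathrm F}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large On the Tracy--Widom law for covariance matrices with log-concave
columns or martingale difference entries}

\bigskip\textbf{Abstract}
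\end{center}

We study the extreme eigenvalues of sample covariance matrices whose dimension
is proportional to the sample size. We prove that they fluctuate as for
Gaussian data in two situations. In the first, the observations are independent
and their quadratic forms concentrate, with no other restriction on the
dependence between coordinates. In the second, the entries are martingale
differences with constant conditional variance and bounded moments, with no
mixing condition. In particular, the largest eigenvalue obeys the Tracy--Widom
law for every centered log-concave distribution whose covariance satisfies the
usual edge regularity condition. This removes the unconditionality and isotropy
assumptions from the theorem of Bao and Xu. For general adapted observations we
locate the extreme eigenvalue within $n^{-2/3+o(1)}$ and show that universality
can fail.

\section{Introduction}

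\qquad Johnstone (2001) proved that the largest eigenvalue of a real Wishart
matrix has Tracy--Widom fluctuations. The same limit holds for matrices with
independent entries (Soshnikov (2002), Pillai and Yin (2014), Ding and Yang
(2018)), for the smallest eigenvalue (Feldheim and Sodin (2010)), and for
general population covariances (Lee and Schnelli (2016) and Knowles and Yin
(2017), after El Karoui (2007) in the complex case). In all these works an
observation is a linear image of a vector with independent coordinates.

Less is known without this structure. The standard test case is a sample from a
log-concave distribution, for instance the uniform distribution on a convex
body. For isotropic log-concave samples the Marchenko--Pastur law is due to
Pajor and Pastur (2009), see also Bai and Zhou (2008), and the convergence of
the extreme eigenvalues is due to Chafa\"{\i} and Tikhomirov (2018). Bao and Xu
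(2025) proved eigenvalue rigidity for these samples. They obtained the
Tracy--Widom law when the distribution is also \emph{unconditional}, that is,
invariant under all sign changes of the coordinates. Fan \textit{et al.} (2026)
proved local laws for independent observations with concentrated quadratic
forms. To our knowledge, the Tracy--Widom law for general log-concave samples
has remained open.

A second question concerns dependence between observations. Merlev\`ede,
Peligrad and Peligrad (2015) proved the Marchenko--Pastur law for entries that
are martingale differences in lexicographic order. They do not consider extreme
eigenvalues. The edge universality theorems for correlated entries, such as
that of Alt \textit{et al.} (2020), require decay of higher order correlations,
which martingale differences need not have.

In this paper we answer both questions. For independent observations we prove
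edge universality assuming only that quadratic forms concentrate. For
martingale differences we prove it assuming constant conditional variance and
moment bounds. The higher conditional moments may depend on the whole past in
an arbitrary way.

We start from the key idea of Merlev\`ede, Peligrad and Peligrad (2015), who
build on Chatterjee (2006). The Lindeberg replacement is carried out along an
increasing filtration, so that at each step the past is known, the future is
Gaussian, and only conditional moments enter. At the spectral edge, the
resulting bound on the fourth moment terms is too large by a factor $n^{1/3}$.
We recover this factor from the Gaussian future, which is invariant under sign
changes of the eigenvectors of the past. This symmetry is always present, and
it takes the place of unconditionality. It makes the fourth moment terms
summable, except over roughly the last $n^{2/3}$ steps. For what remains, a
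gain of any power of $n$ is enough.

Several other tools come from earlier work. The comparison of smoothed
eigenvalue counts follows Erd\H{o}s, Yau and Yin (2012) and, column by column,
Pillai and Yin (2014). Our resolvent estimates refine the barrier method of
Batson, Spielman and Srivastava (2012), which was applied to random vectors by
Srivastava and Vershynin (2013) and Chafa\"{\i} and Tikhomirov (2018). The
refinement is a discrete analogue of the method of characteristics, see
Adhikari and Huang (2020). The last step for independent observations is in the
spirit of the expansion of unmatched terms in Schnelli and Xu (2022). The time
scale $n^{2/3}$ is also the decorrelation scale of the Wigner minor process
(Bao \textit{et al.} (2025)).

Section 2 contains the approximation theorems and the limit laws, and Section 3
gives applications. The main proofs are in Section 4. They use three technical
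results, which are proved in Section 5.

We write $a\ll b$ if $a\le Cb$ with $C$ independent of $n$, and $a\asymp b$ if
$a\ll b\ll a$. The Euclidean, operator, Frobenius and $\mathbb L^q$ norms are
denoted by $|\cdot|$, $\Vert\cdot\Vert$, $\fro{\cdot}$ and
$\Vert\cdot\Vert_q$. For a matrix, $|B|=(B^*B)^{1/2}$. Eigenvalues
$\lambda_1\ge\lambda_2\ge\cdots$ are listed in decreasing order.

\section{Results}

Let $p=p_n$ satisfy $p/n\to y\in(0,\infty)$. For each $n$, let $x_1,\dots,x_n$
be random vectors in $\mathbb R^p$ adapted to a filtration
$(\F_t)_{0\le t\le n}$. We consider two conditions. The first is
\begin{equation}\label{iso}
\E(x_tx_t^T|\F_{t-1})=I\quad\text{a.s.}
\end{equation}
The second is that for every $q\ge2$ and $\nu>0$ there is $C_{q,\nu}$ such
that, for all $n$, $t$ and all real symmetric matrices $B$,
\begin{equation}\label{conc}
\E\big(|x_t^TBx_t-\Tr B|^q\,\big|\,\F_{t-1}\big)^{1/q}
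\le C_{q,\nu}\,n^{\nu}\fro{B}\quad\text{a.s.}
\end{equation}
Let $g_1,\dots,g_n$ be independent standard Gaussian vectors in $\mathbb R^p$,
independent of $\F_n$. They satisfy both conditions.

Fix a sign $\varsigma\in\{1,-1\}$ and nonrandom real symmetric $p\times p$
matrices $A=A_n$, and put
\[
S^x=A+\frac{\varsigma}{n}\sum_{t=1}^nx_tx_t^T,\qquad
S^g=A+\frac{\varsigma}{n}\sum_{t=1}^ng_tg_t^T .
\]
The matrix $A$ will account for a population covariance, and the sign for the
smallest eigenvalue. For $u>\lambda_1(A)$ define
\[
\theta_j(u)=\frac1n\Tr(u-A)^{-j},\qquad v(u)=\frac1{\varsigma-\theta_1(u)} .
\]
We assume throughout that the edge is regular: there are a constant $C_0$ and
numbers $u_*=u_{*,n}$ such that
\begin{equation}\label{reg}
\Vert A\Vert\le C_0,\qquad C_0^{-1}\le u_*-\lambda_1(A)\le C_0,\qquad
\theta_2(u_*)^{1/2}=1-\varsigma\theta_1(u_*).
\end{equation}
Set $\theta_*=\theta_1(u_*)$, $v_*=v(u_*)$ and $E_*=u_*+v_*$. Our first result
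says that $E_*$ is the edge of the spectrum.

\begin{theorem}\label{location}
Assume \eqref{iso} and \eqref{conc}. Then for all $\nu,D>0$ and $n$ large
enough,
\[
\PP\big(|\lambda_1(S^x)-E_*|>n^{-2/3+\nu}\big)\le n^{-D}.
\]
\end{theorem}

The next two theorems identify the fluctuations.

\begin{theorem}\label{independent}
Assume that $x_1,\dots,x_n$ are independent and satisfy \eqref{iso} and
\eqref{conc} for their natural filtration. There is an absolute constant $c>0$
such that for any fixed $k$ and $K$, for $n$ large enough, and for all
$E_1,\dots,E_k$ with $|E_i-E_*|\le Kn^{-2/3}$,
\begin{multline}\label{univ}
\PP\big(\lambda_i(S^g)\le E_i-n^{-2/3-c},\ i\le k\big)-n^{-c}
\le\PP\big(\lambda_i(S^x)\le E_i,\ i\le k\big)\\
\le\PP\big(\lambda_i(S^g)\le E_i+n^{-2/3-c},\ i\le k\big)+n^{-c}.
\end{multline}
\end{theorem}

Write $x_t=(X_{t1},\dots,X_{tp})^T$. Let $\F_{tj}$ be generated by the entries
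which strictly precede $X_{tj}$ in lexicographic order.

\begin{theorem}\label{martingale}
Assume that, for all $n,t,j$ and $q\ge2$, almost surely
\begin{equation}\label{mart}
\E(X_{tj}|\F_{tj})=0,\qquad\E(X_{tj}^2|\F_{tj})=1,\qquad
\E(|X_{tj}|^q\,|\,x_1,\dots,x_{t-1})\le C_q .
\end{equation}
Then the conclusion \eqref{univ} holds.
\end{theorem}

\begin{remark}
Conditions \eqref{iso} and \eqref{conc} alone do not imply \eqref{univ}, even
if $\E(x_t|\F_{t-1})=0$. Take $A=0$ and $\varsigma=1$. Let the coordinates of
$x_t$ in an orthonormal eigenbasis of $\sum_{s<t}x_sx_s^T$ be independent
random signs. The characteristic polynomial $P_t$ of
$n^{-1}\sum_{s\le t}x_sx_s^T$ then satisfies $P_t=P_{t-1}-P_{t-1}'/n$, a
recursion that appears in Batson, Spielman and Srivastava (2012). Hence the
eigenvalues are not random.
\end{remark}

\noindent\textbf{Convergence results.} We now combine \eqref{univ} with the
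known limits for Gaussian data. Put $W=n^{-1}\sum_tx_tx_t^T$, and let
$\mathrm{TW}_1$ be the Tracy--Widom law of the Gaussian orthogonal ensemble.

\medskip

1. \textbf{The largest eigenvalue.}

Let $\Sigma=\Sigma_n$ be a covariance matrix with eigenvalues
$\sigma_1\ge\dots\ge\sigma_p>0$. Choose $\zeta\in(0,1/\sigma_1)$ so that the
numbers $r_i=\sigma_i\zeta/(1-\sigma_i\zeta)$ satisfy $\sum_ir_i^2=n$, and set
\[
\mu_n=\frac1\zeta\Big(1+\frac1n\sum_ir_i\Big),\qquad
s_n=\frac1\zeta\Big(1+\frac1n\sum_ir_i^3\Big)^{1/3}.
\]
The usual regularity condition is
\begin{equation}\label{Sigma}
\liminf_n\sigma_p>0,\qquad\limsup_n\sigma_1<\infty,\qquad
\limsup_n\sigma_1\zeta<1 .
\end{equation}
It holds for $\Sigma=I$. For Gaussian vectors, Lee and Schnelli (2016) proved
that \eqref{Sigma} implies
\begin{equation}\label{TW}
s_n^{-1}n^{2/3}\big(\lambda_1(\Sigma^{1/2}W\Sigma^{1/2})-\mu_n\big)
\Rightarrow\mathrm{TW}_1 .
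\end{equation}

\begin{corollary}\label{largest}
If $(x_t)$ is as in Theorem \ref{independent} or Theorem \ref{martingale} and
\eqref{Sigma} holds, then \eqref{TW} holds.
\end{corollary}

\noindent\textbf{Proof.} We have $\lambda_1(\Sigma^{1/2}W\Sigma^{1/2})\le E$ if
and only if $\lambda_1(W-E\Sigma^{-1})\le0$. Take $\varsigma=1$ and
$A=-E\Sigma^{-1}$, and note that $\zeta\asymp\mu_n\asymp s_n\asymp1$. If
$E=\mu_n$ and $u_*=-\zeta\mu_n$, the eigenvalues of $(u_*-A)^{-1}$ are
$r_i/(\zeta\mu_n)$. So \eqref{reg} holds, $v_*=\zeta\mu_n$ and $E_*=0$.

For any $A$, the function $\theta_1+\theta_2^{1/2}$ decreases in each of the
differences $u-\lambda_i(A)$. Hence a perturbation of $A$ moves $u_*$ by at
most the norm of the perturbation. For $E=\mu_n+O(n^{-2/3})$, condition
\eqref{reg} therefore persists and $E_*=O(n^{-2/3})$. Apply \eqref{univ} with
$k=1$ and $E_1=0$. Since $I\le\sigma_1\Sigma^{-1}$, the shifts
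$\pm n^{-2/3-c}$ are absorbed by changing $E$ by $\pm\sigma_1n^{-2/3-c}$. The
Gaussian case and the continuity of $\mathrm{TW}_1$ give the result.
$\lozenge$

\medskip

2. \textbf{The smallest eigenvalue.}

If $y<1$, $A=0$ and $\varsigma=-1$, then \eqref{reg} holds with
$u_*=\sqrt{p/n}-p/n$, and $E_*=-(1-\sqrt{p/n})^2$. The next statement holds for
Gaussian vectors by Feldheim and Sodin (2010), so it follows from \eqref{univ}.

\begin{corollary}\label{smallest}
If $(x_t)$ is as in Theorem \ref{independent} or Theorem \ref{martingale} and
$y<1$, then
\[
\frac{(\sqrt n-\sqrt p)^2-n\lambda_p(W)}
{(\sqrt n-\sqrt p)(p^{-1/2}-n^{-1/2})^{1/3}}\Rightarrow\mathrm{TW}_1 .
\]
\end{corollary}

\section{Applications}

Here and later we use Burkholder's inequality in the following form: for
martingale differences $(d_j)$ and $q\ge2$,
\begin{equation}\label{burk}
\Big\Vert\sum_jd_j\Big\Vert_q\le C_q\Big(\sum_j\Vert d_j\Vert_q^2\Big)^{1/2}.
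\end{equation}

\textbf{Example 1.} Our main application is to log-concave samples.

\begin{corollary}\label{logconcave}
Let $Z_1,\dots,Z_n$ be independent centered log-concave vectors in
$\mathbb R^p$ with a common covariance $\Sigma$ satisfying \eqref{Sigma}. Then
\[
s_n^{-1}n^{2/3}\Big(\lambda_1\Big(\frac1n\sum_tZ_tZ_t^T\Big)-\mu_n\Big)
\Rightarrow\mathrm{TW}_1 .
\]
If $\Sigma=I$, the $k$ largest eigenvalues have the same joint limit as for
Gaussian data, and for $y<1$ the conclusion of Corollary \ref{smallest} holds.
\end{corollary}

\noindent\textbf{Proof of Corollary \ref{logconcave}.} The vector
$x=\Sigma^{-1/2}Z_t$ is isotropic and log-concave. By Klartag (2023) it
satisfies the Poincar\'e inequality
$\operatorname{Var}f(x)\le\Lambda^2\E|\nabla f(x)|^2$ with
$\Lambda^2\ll\log p$. A standard consequence is
$\Vert f-\E f\Vert_q\le C_q\Lambda\Vert\,|\nabla f|\,\Vert_q$ for $q\ge2$.
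Applying this to $x^TBx$ and then to $|Bx|$ gives
\[
\Vert x^TBx-\Tr B\Vert_q\le2C_q\Lambda\Vert\,|Bx|\,\Vert_q
\le2C_q\Lambda\big(\fro B+C_q\Lambda\Vert B\Vert\big).
\]
So \eqref{conc} holds, and Theorem \ref{independent} and its corollaries apply.
$\lozenge$

\medskip

Only the bound $\Lambda=n^{o(1)}$ was used. The corollary therefore also covers
centered images of standard Gaussian vectors under maps with bounded Lipschitz
constants, such as random feature maps, whenever \eqref{Sigma} holds.

\medskip

\textbf{Example 2.} Let $(D_j)_{j\in\mathbb Z}$ be martingale differences for a
filtration $(\mathcal H_j)$, with $\E D_j^2=1$. The conditional variance may be
random, as in an ARCH model. Assume that for every $q\ge2$
\[
\sum_{a\ge0}\sup_j\Vert\E(D_j^2|\mathcal H_{j-a})-1\Vert_q<\infty .
\]
Let the $x_t$ be independent copies of $(D_1,\dots,D_p)^T$. The global spectrum
of this model is treated in Example 3 of Merlev\`ede, Peligrad and Peligrad
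(2015). Condition \eqref{iso} is clear, and
\begin{equation}\label{split}
x^TBx-\Tr B=\sum_jB_{jj}(D_j^2-1)+2\sum_jD_j\sum_{l<j}B_{jl}D_l .
\end{equation}
By H\"older's inequality and two uses of \eqref{burk}, the second sum has
$\mathbb L^q$ norm $\ll\fro B$. In the first sum write
\[
D_j^2-1=\sum_{a\ge0}
\big(\E(D_j^2|\mathcal H_{j-a})-\E(D_j^2|\mathcal H_{j-a-1})\big)
\]
and use \eqref{burk} for each $a$. This proves \eqref{conc}, so Corollaries
\ref{largest} and \ref{smallest} apply.

\medskip

\textbf{Example 3.} Fix $C>1$ and let an observer generate the entries in
lexicographic order. At each step the observer sees all previous entries and
chooses any law on $[-C,C]$ with mean zero and variance one for the next entry.
By Theorem \ref{martingale}, no strategy changes the limit \eqref{TW}.

\section{Proofs}

An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$,
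its probability is at least $1-n^{-D}$ for large $n$. All such statements are
uniform in the indices, vectors and matrices involved, so polynomially many of
them may be combined. We write $Z\prec b$, or $Z=O_\prec(b)$, if
$|Z|\le n^\nu b$ w.o.p.\ for every $\nu>0$. By \eqref{conc}, for any
$\F_{t-1}$-measurable complex matrix $B$,
\begin{equation}\label{qf}
x_t^TBx_t-\Tr B\prec\fro B,\qquad\text{and}\qquad
x_t^TBx_t\prec\Tr B\ \text{ if }B\ge0 .
\end{equation}
In particular $x_t^Ta\prec|a|$ for $\F_{t-1}$-measurable vectors $a$, and
$|x_t|\prec n^{1/2}$.

Fix $\varepsilon\in(0,1/20)$ and put
\[
\delta=n^{-1/3+\varepsilon},\qquad\eta=n^{-2/3-3\varepsilon}.
\]
We write $Z\lesssim b$ if $|Z|\le n^{C\varepsilon}b$ w.o.p., where $C$ is an
absolute constant. The variables whose expectations we take have second moments
bounded by a fixed power of $n$. So these bounds pass to expectations.

\subsection{Proof of Theorem \ref{location}}\label{secloc}

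By \eqref{reg} there is a constant $c_0>0$ such that $u-\lambda_1(A)$,
$\theta_1$, $\theta_2$, $\theta_3$ and $1-\varsigma\theta_1$ are all $\asymp1$
for $|u-u_*|\le c_0$. On this interval
\[
v'=-v^2\theta_2,\qquad v'(u_*)=-1,\qquad
v''=2v^2(\theta_3+v\theta_2^2)\asymp1 .
\]
For $\varsigma=-1$ the last relation uses $\theta_2^2\le\theta_1\theta_3$. Put
$\tau_t=1-t/n$ and
\[
\psi_t(u)=u+\frac tnv(u),\qquad
\rho_t(u)=\frac{\psi_t'(u)}{\theta_2(u)}=\frac1{\theta_2(u)}-\frac tnv(u)^2 .
\]
We have $\psi_t'(u)=\tau_t+(1-\tau_t)(v'(u)-v'(u_*))$. Hence, for a small
constant $c_1\in(0,c_0)$,
\begin{equation}\label{rho}
\rho_t(u_*+d)\asymp\tau_t+d\quad(0\le d\le c_0),\qquad
\psi_t'\ge\tau_t/2\ \text{ on }[u_*-c_1\tau_t,u_*+c_0].
\end{equation}
Let $S_t=A+\varsigma n^{-1}\sum_{s\le t}x_sx_s^T$. Define the \emph{barrier}
$U_t(u)>\lambda_1(S_t)$ and its resolvent by
\begin{equation}\label{barrierdef}
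R_t(u)=(U_t(u)-S_t)^{-1},\qquad\frac1n\Tr R_t(u)=\theta_1(u).
\end{equation}
Proposition \ref{barrier} in Section \ref{tech} shows that $U_t(u)$ follows
$\psi_t(u)$.

Let $n-2\le N\le n$ and write $V_d=U_N(u_*+d)$ and
$\lambda_\alpha=\lambda_\alpha(S_N)$. Since $\psi_n(u_*)=E_*$ and
$\psi_n'(u_*)=0$, Proposition \ref{barrier} and \eqref{rho} give, w.o.p.,
\begin{equation}\label{Vd}
|V_d-E_*|\ll d^2,\qquad\sum_\alpha(V_d-\lambda_\alpha)^{-2}\asymp n/d
\qquad(\delta\le d\le c_0).
\end{equation}
In particular $\lambda_1\le E_*+C\delta^2$. Now take $d=\delta\log n$ and
suppose that $\lambda_1\le E_*-d^2$. Then
$V_d-\lambda_\alpha\ll V_\delta-\lambda_\alpha$ for every $\alpha$, and
\eqref{Vd} gives $n/\delta\ll n/d$, which is false for large $n$. Since
$\varepsilon$ is arbitrary, the theorem follows. $\lozenge$

\medskip

The same estimates give the bounds needed for the replacement.

\begin{lemma}\label{resolvent}
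Let $n-2\le N\le n$ and let $x_1,\dots,x_N$ satisfy \eqref{iso} and
\eqref{conc}. Let $G=(z-S_N)^{-1}$, where $|z-E_*|\le\delta^2$ and
$|\im z|\ge\eta$. Then:
\begin{itemize}
\item[(a)] w.o.p., $E_*-\lambda_\alpha\gg(\alpha/n)^{2/3}$ for all
$\alpha\ge n^{4\varepsilon}$;
\item[(b)] $|z-\lambda_\alpha|^{-1}\lesssim(n/\alpha)^{2/3}$ for all $\alpha$,
and hence $\fro G\lesssim n^{2/3}$ and $\Tr|G|\lesssim n$;
\item[(c)] $n^{-1}\Tr G-\theta_*\lesssim n^{-1/3}$;
\item[(d)] $|Ga|^2\lesssim n^{1/3}\tau_s^{-3}$ if $\tau_s\ge\delta$ and $a$ is
a real $\F_s$-measurable unit vector.
\end{itemize}
\end{lemma}

\noindent\textbf{Proof.} By \eqref{Vd}, at most $Cnd^3$ eigenvalues exceed
$E_*-d^2$. Using dyadic values of $d$ and enlarging $C$, this holds w.o.p.\ for
all $d\ge\delta$ at once. This proves (a). Part (b) follows from (a) for
$\alpha\ge n^{4\varepsilon}$, and from $|z-\lambda_\alpha|\ge\eta$ otherwise.

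Write $R_t=R_t(u_*+\delta)$. Since $|z-V_\delta|\ll\delta^2$,
\begin{equation}\label{GR}
|z-\lambda_\alpha|^{-1}\ll n^{5\varepsilon}(V_\delta-\lambda_\alpha)^{-1}.
\end{equation}
Hence $|\Tr G-\Tr R_N|\ll\delta^2n^{5\varepsilon}\Tr R_N^2\lesssim n^{2/3}$.
Also $n^{-1}\Tr R_N=\theta_*+O(\delta)$, which gives (c).

For (d), apply Proposition \ref{barrier} up to time $s$ to $u=u_*-c_1\tau_s$
and to $u=u_*+\delta$. By \eqref{rho}, w.o.p.
\[
U_s(u_*+\delta)-\lambda_1(S_s)\ge U_s(u_*+\delta)-U_s(u_*-c_1\tau_s)
\gg\tau_s^2 .
\]
So $\Vert R_s\Vert\ll\tau_s^{-2}$. Parts (ii) and (iii) of the proposition give
$|R_Na|^2\ll(\tau_s/\delta)\tau_s^{-4}$, and \eqref{GR} completes the proof.
$\lozenge$

\subsection{Proof of Theorem \ref{independent}}

The first three steps use only \eqref{iso} and \eqref{conc}. Independence
enters in Step 4.

\medskip

\noindent\textbf{Step 1. Smoothing.} For $|E-E_*|\le(K+1)n^{-2/3}$ put
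\[
f_E(\lambda)=\frac2\pi\arg(E+\ii\eta-\lambda)
-\frac1\pi\arg(E+2\ii\eta-\lambda),\qquad
\N_E(S)=\sum_\alpha f_E(\lambda_\alpha(S)).
\]
The function $2\arctan r-\arctan2r$ increases from $0$ to $\pi/2$ on
$[0,\infty)$ and is $O(r^3)$. Therefore $0\le f_E\le1$ and
$|f_E(\lambda)-I(\lambda>E)|\ll(\eta/|\lambda-E|)^3$. Let
$\ell=n^{-2/3-\varepsilon}$. By Lemma \ref{resolvent}(a), for $S=S^x$ or $S^g$
these errors, summed over the eigenvalues with $|\lambda_\alpha-E|\ge\ell$, are
$O(n^{-2\varepsilon})$ w.o.p.

Let $\varphi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/3]$ and
to $0$ on $[2/3,\infty)$. Put $F(S)=\prod_{i\le k}\varphi(\N_{E_i}(S)-i+1)$.
Then, w.o.p.,
\[
I\big(\lambda_i(S)\le E_i-\ell,\ i\le k\big)\le F(S)\le
I\big(\lambda_i(S)\le E_i+\ell,\ i\le k\big).
\]
We shall prove that, uniformly in $|E_i-E_*|\le(K+1)n^{-2/3}$,
\begin{equation}\label{aim}
\E F(S^x)-\E F(S^g)\lesssim n^{-1/36}.
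\end{equation}
Using \eqref{aim} at the points $E_i\pm\ell$, with $\varepsilon$ a small
absolute constant, gives \eqref{univ} with $c=\varepsilon/2$.

\medskip

\noindent\textbf{Step 2. Replacement along the filtration.} Put
$H_t=S_{t-1}+\varsigma n^{-1}\sum_{s>t}g_sg_s^T$. Then
\begin{equation}\label{tele}
\E F(S^x)-\E F(S^g)=\sum_{t=1}^n
\E\Big(F\big(H_t+\tfrac\varsigma nx_tx_t^T\big)
-F\big(H_t+\tfrac\varsigma ng_tg_t^T\big)\Big).
\end{equation}
Lemma \ref{resolvent} applies to $H_t$ with $N=n-1$. Let
$z_{2i-1}=E_i+\ii\eta$ and $z_{2i}=E_i+2\ii\eta$. For $j\le2k$ and $x=x_t$ or
$g_t$, set
\[
G_j=(z_j-H_t)^{-1},\qquad m_j=n^{-1}\Tr G_j,\qquad q_j=n^{-1}x^TG_jx .
\]
Adding $(g_s)_{s>t}$ to $\F_{t-1}$ does not change the conditional law of $x$.
So \eqref{qf} and Lemma \ref{resolvent} give $q_j-m_j\lesssim n^{-1/3}$ and
$m_j-\theta_*\lesssim n^{-1/3}$.

Adding $\varsigma xx^T/n$ to $H_t$ multiplies $\det(z_j-H_t)$ by
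$1-\varsigma q_j$. By continuity along the segment from $0$ to $x$, it changes
$\sum_\alpha\arg(z_j-\lambda_\alpha)$ by the principal value of
$\arg(1-\varsigma q_j)$. Let $\chi(q)$ be $\arg(1-\varsigma q)$ times a smooth
cutoff which equals $1$ for $|q-\theta_*|\le(1-\varsigma\theta_*)/4$ and
vanishes for $|q-\theta_*|\ge(1-\varsigma\theta_*)/2$. Then, w.o.p.,
$F(H_t+\varsigma xx^T/n)=\Psi(\N,q)$, where $\N=(\N_{E_i}(H_t))_{i\le k}$ and
\[
\Psi(\N,q)=\prod_{i\le k}\varphi\Big(\N_i-i+1+\frac2\pi\chi(q_{2i-1})
-\frac1\pi\chi(q_{2i})\Big).
\]
The derivatives of $\Psi$ are bounded uniformly in $n$.

Expand $\Psi$ to third order in the variables $\re q_j$ and $\im q_j$ around
$q=m$. The remainder is $\lesssim n^{-4/3}$. The terms of order zero cancel in
\eqref{tele}, and those of order one have mean zero by \eqref{iso}. For
nonrandom symmetric matrices define the $\F_{t-1}$-measurable multilinear forms
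\[
\Delta_t(B_1,\dots,B_l)=
\E\Big(\prod_{i\le l}(x_t^TB_ix_t-\Tr B_i)\Big|\F_{t-1}\Big)
-\E\prod_{i\le l}(g_t^TB_ig_t-\Tr B_i).
\]
Up to the remainder, the $t$-th term of \eqref{tele} is a linear combination,
with bounded coefficients, of boundedly many quantities
\begin{equation}\label{terms}
n^{-l}\,\E\big(w\,\Delta_t(B_1,\dots,B_l)\big),\qquad l=2,3 .
\end{equation}
Here each $B_i$ is one of the matrices $\re G_j$, $\im G_j$, and $w$ is the
corresponding derivative of $\Psi$ at $(\N,m)$. The weight $w$ depends only on
the eigenvalues of $H_t$.

Condition \eqref{conc} gives $\Delta_t(B_1,\dots,B_l)\lesssim n^{2l/3}$. In
Step 4 we prove the slightly better bound
\begin{equation}\label{gain}
\E\big(w\,\Delta_t(B_1,\dots,B_l)\big)\lesssim n^{2l/3-1/12},\qquad l=2,3 .
\end{equation}
By \eqref{gain}, the terms with $l=3$ contribute $\lesssim n^{-1/12}$ to
\eqref{tele}. The terms with $l=2$ and $\tau_{t-1}<n^{-5/18}$ contribute
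$\lesssim n^{13/18}n^{-3/4}=n^{-1/36}$.

\medskip

\noindent\textbf{Step 3. Averaging over the Gaussian future.} Consider now
$l=2$ and $\tau:=\tau_{t-1}\ge n^{-5/18}$. By \eqref{iso},
$\Delta_t(B_1,B_2)=\kappa_4(B_1,B_2)$, where
\[
\kappa_4=\E(x_t^{\otimes4}|\F_{t-1})-\E g_t^{\otimes4}
\]
is a symmetric tensor and each matrix fills two of its arguments. By
\eqref{conc},
\begin{equation}\label{kappa}
|\kappa_4(B,B')|\ll n^\varepsilon\fro B\fro{B'}
\quad\text{for all matrices }B,B'.
\end{equation}
Let $(a_\alpha)$ be an $\F_{t-1}$-measurable orthonormal eigenbasis of
$S_{t-1}$, and let $O=\sum_\alpha\pm a_\alpha a_\alpha^T$ with any choice of
signs. Given $\F_{t-1}$, the vectors $(Og_s)_{s>t}$ have the same law as
$(g_s)_{s>t}$. Since $OS_{t-1}O=S_{t-1}$, this substitution turns $H_t$ into
$OH_tO$. It leaves $w$ and $\kappa_4$ unchanged and turns $B_i$ into $OB_iO$.
Averaging over the signs with Lemma \ref{signs}, we get
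\begin{equation}\label{averaged}
\big|\E(w\,\kappa_4(B_1,B_2))\big|\ll n^\varepsilon\,
\E\Big(|w|\,\fro{B_2}\big(\Tr|B_1|\,
\max_\alpha a_\alpha^T|B_1|a_\alpha\big)^{1/2}\Big).
\end{equation}
Lemma \ref{resolvent}(d) applies to the $a_\alpha$, because $\tau\ge\delta$.

Suppose first that one of the two matrices is an imaginary part, say
$B_1=\im G_j$. Then $|B_1|=(\im z_j)|G_j|^2$, so
$\Tr|B_1|\lesssim n^{2/3}$ and
$a_\alpha^T|B_1|a_\alpha\lesssim n^{-1/3}\tau^{-3}$. By \eqref{averaged}, the
term \eqref{terms} is $\lesssim n^{-7/6}\tau^{-3/2}$. Its sum over the values
of $t$ under consideration is $\lesssim n^{-1/6}n^{5/36}=n^{-1/36}$.

Suppose now that both matrices are real parts. Since $\chi$ vanishes on
$\mathbb R$, the function $\Psi(\N,\cdot)$ is constant on $\mathbb R^{2k}$.
Therefore $|w|\ll\max_j|\im m_j|\lesssim n^{-1/3}$. For $B_1=\re G_j$ we have
$\Tr|B_1|\lesssim n$ and
$a_\alpha^T|B_1|a_\alpha\le|G_ja_\alpha|\lesssim n^{1/6}\tau^{-3/2}$. So
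\eqref{terms} is $\lesssim n^{-13/12}\tau^{-3/4}$, and its sum over $t$ is
$\lesssim n^{-1/12}$.

We have shown that \eqref{gain} implies \eqref{aim}.

\medskip

\noindent\textbf{Step 4. Proof of \eqref{gain} for independent vectors.} Now
$\Delta_t$ is not random. Multiply $x_t$ by an independent random sign. This
does not change its quadratic forms. The resulting vector has vanishing odd
cumulants and fourth cumulant tensor $\kappa_4$. Let $\kappa_6$ be its sixth
cumulant tensor. The moment--cumulant formula gives
\[
\Delta_t(B_1,B_2,B_3)=\kappa_6(B_1,B_2,B_3)+4\kappa_4(B_1,B_2B_3)
+4\kappa_4(B_2,B_1B_3)+4\kappa_4(B_3,B_1B_2).
\]
By \eqref{conc} and \eqref{kappa},
$|\kappa_6(B_1,B_2,B_3)|\ll n^\varepsilon\prod_i\fro{B_i}$. Since $\kappa_6$ is
symmetric, this bound extends to arbitrary complex matrices.

Let $G,G',G''$ be resolvents of $H_t$ at points among $z_j,\bar z_j$. Let $M$
be one of the three symmetric matrices
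\[
\kappa_4(\cdot,G'),\qquad n^{-2/3}\kappa_4(\cdot,G'G''),\qquad
n^{-2/3}\kappa_6(\cdot,G',G''),
\]
obtained by leaving two indices free. In each case $\fro M\lesssim n^{2/3}$. By
multilinearity, \eqref{gain} follows from
\begin{equation}\label{aim4}
\E\big(w\Tr(MG)\big)\lesssim n^{5/4}.
\end{equation}

Let $G=(z-H_t)^{-1}$ and $\Pi=(z-v_*-A)^{-1}$. Since $z-v_*=u_*+o(1)$, we have
$\Vert\Pi\Vert\ll1$. The identity $G=\Pi+\Pi(H_t-A-v_*)G$ gives
\begin{equation}\label{self}
\Tr(MG)=\Tr(M\Pi)+\frac1n\sum_x\varsigma\,x^TGM\Pi x-v_*\Tr(GM\Pi),
\end{equation}
where $x$ runs over the $n-1$ independent vectors that make up $H_t$. The first
term is $\lesssim n^{7/6}$.

Fix one of these vectors $x$, and mark with $\circ$ the quantities computed
from $H_t-\varsigma xx^T/n$. They are independent of $x$, and Lemma
\ref{resolvent} applies to them with $N=n-2$. With
$\tilde v=(\varsigma-x^TG^\circ x/n)^{-1}$ we have
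\begin{equation}\label{rankone}
G=G^\circ+\frac{\tilde v}n(G^\circ x)(G^\circ x)^T,\qquad
\varsigma x^TG=\tilde v\,x^TG^\circ,\qquad\tilde v-v_*\lesssim n^{-1/3},
\end{equation}
and likewise for $G'$ and $G''$. Since $|G^\circ x|\lesssim n^{2/3}$,
\begin{equation}\label{stable}
\fro{G-G^\circ}\lesssim n^{1/3},\qquad\fro{M-M^\circ}\lesssim n^{1/3},\qquad
w-w^\circ\lesssim n^{-1/3}.
\end{equation}
The last bound holds because $w$ is a Lipschitz function of $(\N,m)$. Indeed,
$m$ and $m^\circ$ are both close to $\theta_*$ by Lemma \ref{resolvent}(c),
and, as in Step 2, $\N-\N^\circ$ is made of terms $\arg(1-\varsigma q)$ with
$q-\theta_*\lesssim n^{-1/3}$.

We claim that
\begin{equation}\label{cross}
x^TG^\circ(M-M^\circ)\Pi x\lesssim n^{5/4}.
\end{equation}
Insert \eqref{rankone} for $G'$ and $G''$ in the definition of $M$. A term
containing both rank one increments has Frobenius norm
$\lesssim n^{-2/3}n^{1/3}n^{1/3}=1$. It contributes
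$\lesssim|G^\circ x||x|\lesssim n^{7/6}$ to \eqref{cross}. A term containing
one increment contributes, up to a factor $\lesssim1$,
\[
n^{-1}T(\Pi x,G^\circ x,D_2x,D_3x).
\]
Here $T$ is $\kappa_4$, or it is $n^{-2/3}\kappa_6$ with $G'^\circ$ or
$G''^\circ$ in its last two arguments. Each of $D_2,D_3$ is $G'^\circ$,
$G''^\circ$ or $n^{-2/3}G'^\circ G''^\circ$. By Lemma \ref{resolvent}(b), we may
apply Lemma \ref{quartic} conditionally on the other vectors, at the cost of a
factor $n^{C\varepsilon}$. It bounds this contribution by
$n^{-1}n^{9/4}$ up to such a factor, and \eqref{cross} follows.

By \eqref{qf},
$x^TG^\circ M^\circ\Pi x\prec\fro{G^\circ}\fro{M^\circ}\lesssim n^{4/3}$.
Together with \eqref{rankone}, \eqref{stable} and \eqref{cross}, this gives
\[
w\,\varsigma x^TGM\Pi x-v_*w^\circ\,x^TG^\circ M^\circ\Pi x\lesssim n^{5/4}.
\]
By \eqref{iso} and \eqref{stable},
\[
\E\big(w^\circ x^TG^\circ M^\circ\Pi x\big)
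=\E\big(w^\circ\Tr(G^\circ M^\circ\Pi)\big)
=\E\big(w\Tr(GM\Pi)\big)+O(n^{1+C\varepsilon}).
\]
Multiply \eqref{self} by $w$ and take expectations. The last two terms cancel
up to an error $\lesssim n^{5/4}$. (Having $n-1$ summands instead of $n$ costs
only $\lesssim n^{1/3}$.) This proves \eqref{aim4} and the theorem. $\lozenge$

\subsection{Proof of Theorem \ref{martingale}}

Let $\F_t=\sigma(x_1,\dots,x_t)$. Condition \eqref{iso} follows from
\eqref{mart}. With $X_{tj}$ in place of $D_j$, both sums in \eqref{split} are
martingales. So \eqref{burk}, applied conditionally on $\F_{t-1}$, gives
\eqref{conc}. By Steps 1--3 above, it remains to prove \eqref{gain}.

Condition on $\F_{t-1}$ and $(g_s)_{s>t}$, so that the $B_i$ are fixed. Let
$(e_j)$ be the canonical basis. Lemma \ref{resolvent}(d) with $s=0$ and Lemma
\ref{resolvent}(b) give
\[
\max_j|B_ie_j|\lesssim n^{1/6},\qquad
\sum_j(B_i)_{jj}^2\le\Tr|B_i|\,\max_j|B_ie_j|\lesssim n^{7/6}.
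\]
By \eqref{burk}, the diagonal part of each centered quadratic form has
$\mathbb L^3$ norm $\lesssim n^{7/12}$, while the whole form has $\mathbb L^3$
norm $\lesssim n^{2/3}$. Deleting the diagonals of the $B_i$ thus changes
$\Delta_t$ by $\lesssim n^{2l/3-1/12}$, and we may assume that they vanish.

We now replace the coordinates one at a time, again along the filtration. At
the vector $(X_{t1},\dots,X_{t,j-1},\xi,g_{t,j+1},\dots,g_{tp})$, the $i$-th
form equals $P_i+\xi Q_i$. The variables $P_i$ and $Q_i$ depend only on the
earlier entries and the later Gaussian coordinates, and \eqref{burk} gives
$\Vert Q_i\Vert_6\ll|B_ie_j|$. By \eqref{mart}, the terms of degree at most two
in $\xi$ of $\prod_{i\le l}(P_i+\xi Q_i)$ have the same mean for $\xi=X_{tj}$
and $\xi=g_{tj}$. For $l=2$ there is no other term. For $l=3$ the difference is
$\E(X_{tj}^3Q_1Q_2Q_3)\lesssim n^{1/2}$, and its sum over $j$ is
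$\lesssim n^{3/2}$. Hence $\Delta_t(B_1,\dots,B_l)\lesssim n^{2l/3-1/12}$ for
the original matrices. Since $w$ is bounded, \eqref{gain} follows. $\lozenge$

\section{Technical Results}\label{tech}

The first result controls the barrier \eqref{barrierdef}. We use the notation
of Section \ref{secloc} and omit the argument $u$.

\begin{proposition}\label{barrier}
Fix $\nu>0$. Let $|u-u_*|\le c_0$, and let $L\le n$ be such that
$\rho_L\ge n^{-1/3+\nu}$. Assume that $x_1,\dots,x_L$ satisfy \eqref{iso} and
\eqref{conc}. Then, for $0\le t\le L$:
\begin{itemize}
\item[(i)] $U_t-\psi_t\prec n^{-2/3}$;
\item[(ii)] w.o.p., $1/2\le\rho_t\,n^{-1}\Tr R_t^2\le2$;
\item[(iii)] for every real $\F_t$-measurable unit vector $a$, w.o.p.,
\[
\frac{|R_La|^2}{\Tr R_L^2}\le2\,\frac{|R_ta|^2}{\Tr R_t^2}.
\]
\end{itemize}
\end{proposition}

\noindent\textbf{Proof.} Write $\theta=\theta_1(u)$ and $v=v(u)$. In this proof
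\[
m_{j,t}=n^{-1}\Tr R_t^j,\qquad J_t=m_{3,t}/m_{2,t}^3 .
\]
We have $U_0=u$, $\rho_0m_{2,0}=1$ and $J_0\ll1$. Let $L'$ be the first time
$t\le L$ at which one of the conditions
\begin{equation}\label{apriori}
1/2\le\rho_tm_{2,t}\le2,\qquad J_t\le J_0+|v|^3+1
\end{equation}
fails, with $L'=\infty$ if there is none. We compute the increments for
$t<\min(L,L')$ and then sum them.

\smallskip

\emph{Scales.} Drop the index $t$, write $x=x_{t+1}$, and put
\[
\beta=(n\rho)^{-1/2},\qquad\gamma=(n\rho^3)^{-1/6}.
\]
Then $\gamma\le n^{-\nu/2}$, $\beta=\rho\gamma^3\ll\gamma^3$ and
$\beta\gamma=n^{-2/3}/\rho\le n^{-1/3}$. From \eqref{apriori} and
$\Vert R\Vert^3\le nm_3$ we get
\begin{equation}\label{scales}
\frac{m_2}n\asymp\beta^2,\qquad\frac{\Vert R\Vert}n\ll\beta\gamma,\qquad
\frac{\fro{R^2}}{\Tr R^2}\le\frac{\Vert R\Vert}{\fro R}\ll\gamma,\qquad
\frac{m_3}{m_2^2}\ll\frac1\rho .
\end{equation}
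The symbol $\M(b)$ will stand for a martingale difference $x^TBx-\Tr B$, where
$B$ is $\F_t$-measurable and $\fro B\ll b$. We take $B=0$ on $\{t\ge L'\}$.
Define $q_j$ and $\xi_j$ by $q_j=n^{-1}x^TR^jx=m_j(1+\xi_j)$. By
\eqref{scales},
\[
\xi_1=\M(\beta),\qquad\xi_2=\M(\gamma),\qquad\xi_3=\M(1),\qquad\xi_4=\M(1).
\]

\emph{One step.} For $|h|\le3|v|/n$ let $R_h=R(I+hR)^{-1}$ and
$\tilde v=(\varsigma-n^{-1}x^TR_hx)^{-1}$. Since
$|h|\Vert R\Vert\ll\beta\gamma$, uniformly in $h$,
\begin{equation}\label{vtilde}
\tilde v=v+v^2\theta\xi_1+O_\prec(\beta\gamma).
\end{equation}
In particular $1-\varsigma n^{-1}x^TR_hx>0$ w.o.p. Then
$U_t+h>\lambda_1(S_{t+1})$ and
\begin{equation}\label{SM}
(U_t+h-S_{t+1})^{-1}=R_h+\frac{\tilde v}nR_hxx^TR_h .
\end{equation}
Let $\Delta$ denote the change in a quantity when $R$ is replaced by the matrix
\eqref{SM}. Taking traces of powers gives
\begin{align}
n\Delta m_1&\simeq-nh\,m_2+\tilde vq_2,\label{m1}\\
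n\Delta m_2&\simeq-2nh\,m_3+2\tilde vq_3+\tilde v^2q_2^2,\label{m2}\\
n\Delta m_3&\simeq-3nh\,m_4+3\tilde vq_4+3\tilde v^2q_2q_3
+\tilde v^3q_2^3.\label{m3}
\end{align}
Here $\simeq$ means that each term on the right carries its own factor
$1+O(\beta\gamma)$. This holds because $R$ is positive definite and
$|h|\Vert R\Vert\ll\beta\gamma$.

W.o.p.\ \eqref{m1} has opposite signs at the two endpoints $h=\pm3|v|/n$. So
its zero $h=U_{t+1}-U_t$ lies between them. From now on $h$ has this value. By
\eqref{vtilde} and \eqref{m1},
\begin{equation}\label{dU}
nh=v+v\xi_2+v^2\theta\xi_1+O_\prec(\beta\gamma)
=v+\M(\gamma)+O_\prec(\beta\gamma).
\end{equation}
Insert $\tilde v=v+O_\prec(\beta)$ and $nh=v(1+\xi_2)+O_\prec(\beta)$ in
\eqref{m2}. Since $\beta/\rho=\gamma^3$, we obtain
\[
\frac{n\Delta m_2}{m_2^2}=v^2+2v\frac{m_3}{m_2^2}(\xi_3-\xi_2)+2v^2\xi_2
+O_\prec(\gamma^2)=v^2+\M(1/\rho)+O_\prec(\gamma^2).
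\]
In particular $\Delta m_2/m_2\prec\beta\gamma^3$, and therefore
\begin{align}
n\Delta(1/m_2)&=-v^2+\M(1/\rho)+O_\prec(\gamma^2),\label{dinv}\\
\Delta m_2/m_2&=v^2m_2/n+\M(\beta\gamma)+O_\prec(\beta^2\gamma).\label{dlog}
\end{align}
We treat \eqref{m3} in the same way. Here $m_4/(nm_3)\ll\beta\gamma$, and
$1/(nJ)\ll\beta^2$ because $m_2^2\le\theta m_3$. This gives
\[
\frac{\Delta m_3}{m_3}=\frac{3v^2m_2}n+\frac{v^3}{nJ}+\M(\beta\gamma)
+O_\prec(\beta^2\gamma).
\]
Both relative increments are $\prec\beta\gamma$. Combining the last display
with \eqref{dlog} and using $J\ll1$, we find
\begin{equation}\label{dJ}
\Delta J=v^3/n+\M(\beta\gamma)+O_\prec(\beta^2\gamma).
\end{equation}

Now let $a$ be a real $\F_t$-measurable unit vector and $Y=|Ra|^2$. By
\eqref{qf}, $x^TR^ja\prec\Vert R\Vert^{j-1}Y^{1/2}$ for each fixed $j\ge1$.
Expand $R_h^j$ to second order in $h$, and bound the remainder using
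$|x|\prec n^{1/2}$ and $(\beta\gamma)^2\le n^{-2/3}$. This gives
\[
x^TR_h^ja=x^TR^ja+O_\prec\big(\beta\gamma\Vert R\Vert^{j-1}Y^{1/2}\big),
\qquad j=1,2 .
\]
Hence, by \eqref{SM},
\[
\Delta Y=\frac{2v}n\Big((x^TR^2a)(x^TRa)-(1+\xi_2)\,a^TR^3a\Big)
+\frac{v^2m_2}n(x^TRa)^2+O_\prec(\beta^2\gamma Y).
\]
Thus $\Delta Y/Y=v^2m_2/n+\M(\beta\gamma)+O_\prec(\beta^2\gamma)$. The drift is
the same as in \eqref{dlog}, so
\begin{equation}\label{dY}
\Delta\log(Y/m_2)=\M(\beta\gamma)+O_\prec(\beta^2\gamma).
\end{equation}

\emph{Summation.} By \eqref{conc} and \eqref{burk}, a sum of terms $\M(b_t)$
with nonrandom $b_t$ is $\prec(\sum b_t^2)^{1/2}$. Since $\rho_t$ decreases by
$v^2/n$ at each step, sums over $t<L$ satisfy $\sum\rho_t^{-1}\ll n\log n$ and
$\sum\rho_t^{-1-r}\ll n\rho_L^{-r}$ for fixed $r>0$. Consequently
\begin{gather*}
\sum\gamma_t^2\ll n^{2/3}\log n,\qquad
\sum\beta_t\gamma_t\ll n^{1/3}\log n,\qquad\sum\rho_t^{-2}\ll n^{4/3},\\
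\sum\beta_t^2\gamma_t\ll n^{-\nu/2},\qquad
\sum\beta_t^2\gamma_t^2\ll n^{-\nu}.
\end{gather*}
Summing \eqref{dU}, \eqref{dinv} and \eqref{dJ}, we get for $t\le\min(L,L')$
\[
U_t-\psi_t\prec n^{-2/3},\qquad\frac1{m_{2,t}}-\rho_t\prec n^{-1/3},\qquad
J_t-J_0-\frac{v^3t}n\prec n^{-\nu/2}.
\]
If $L'\le L$, the last two estimates show that \eqref{apriori} still holds at
time $L'$. So $L'=\infty$ w.o.p., which proves (i) and (ii). Finally, summing
\eqref{dY} from $t$ to $L-1$ shows that $\log(Y/m_2)$ changes by
$O_\prec(n^{-\nu/2})$. This proves (iii). $\lozenge$

\bigskip

In the last two lemmas $T$ is a symmetric tensor of order four such that
\begin{equation}\label{flat}
|T(B,B')|\le\fro B\fro{B'}\quad\text{for all matrices }B,B',
\end{equation}
and $(a_\alpha)$ is an orthonormal basis of $\mathbb R^p$. Neither is random.

\begin{lemma}\label{signs}
Let $O=\sum_\alpha\pm a_\alpha a_\alpha^T$ with independent uniform signs. For
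real symmetric $B$ and $B'$,
\[
|\E\,T(OBO,OB'O)|\le3\fro{B'}
\big(\Tr|B|\,\max_\alpha a_\alpha^T|B|a_\alpha\big)^{1/2}.
\]
\end{lemma}

\noindent\textbf{Proof.} Work in the basis $(a_\alpha)$, and put
$\Gamma_{\alpha\beta}=T_{\alpha\alpha\beta\beta}$ and
$d_\alpha=a_\alpha^T|B|a_\alpha$. Applying \eqref{flat} to diagonal matrices
gives $\Vert\Gamma\Vert\le1$. Only paired indices survive the averaging, so by
the symmetry of $T$,
\[
\E\,T(OBO,OB'O)=\sum_{\alpha,\beta}\Gamma_{\alpha\beta}B_{\alpha\alpha}
B'_{\beta\beta}+2\sum_{\alpha\ne\beta}\Gamma_{\alpha\beta}B_{\alpha\beta}
B'_{\alpha\beta}.
\]
The spectral decomposition of $B$ gives
$B_{\alpha\beta}^2\le d_\alpha d_\beta$. The first sum is therefore at most
$\fro{B'}(\sum d_\alpha^2)^{1/2}$ in absolute value. By the Cauchy--Schwarz
inequality, the second is at most
$\fro{B'}(\sum|\Gamma_{\alpha\beta}|^2d_\alpha d_\beta)^{1/2}$. Each row of
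$\Gamma$ has norm at most one, so both sums under the square roots are bounded
by $\max_\alpha d_\alpha\sum_\alpha d_\alpha$. $\lozenge$

\begin{lemma}\label{quartic}
Let $x$ satisfy \eqref{iso} and \eqref{conc} without conditioning. Let
$\Pi,D_1,D_2,D_3$ be nonrandom complex matrices with $\Vert\Pi\Vert\le1$.
Assume that each $D_i$ is diagonal in the basis $(a_\alpha)$ and that
$|D_ia_\alpha|\le(n/\alpha)^{2/3}$. Then
\[
T(\Pi x,D_1x,D_2x,D_3x)\prec n^{9/4}.
\]
\end{lemma}

\noindent\textbf{Proof.} For $d=1,2,4,\dots$ let $P_d$ be the projection on the
span of $\{a_\alpha:d\le\alpha<2d\}$. There are $O(\log n)$ such projections.
So it is enough to bound $T(\Pi x,y_1,y_2,y_3)$ with $y_i=D_iP_{d_i}x$, and by
symmetry we may assume $d_1\le d_2\le d_3$. By \eqref{qf},
\begin{equation}\label{yi}
|y_i|\prec(n/d_i)^{2/3}d_i^{1/2}=n^{2/3}d_i^{-1/6}.
\end{equation}
We bound the form in two ways. First, by \eqref{flat},
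\[
|T(\Pi x,y_1,y_2,y_3)|\le|x||y_1||y_2||y_3|\prec n^{1/2}|y_1||y_2||y_3|.
\]
Second, by the Cauchy--Schwarz inequality it is at most
$Q(x)^{1/2}|y_1||y_2||y_3|$, where
\[
Q(x)=\sum_{d_1\le\alpha<2d_1}\ \sum_{d_2\le\beta<2d_2}
|T(\Pi x,a_\alpha,a_\beta,\cdot)|^2 .
\]
By \eqref{flat} and symmetry, each matrix $T(\cdot,a_\alpha,a_\beta,\cdot)$ has
Frobenius norm at most one. So $Q$ is a nonnegative quadratic form with trace
at most $d_1d_2$, and $Q(x)\prec d_1d_2$ by \eqref{qf}. Taking the geometric
mean of the two bounds and using \eqref{yi},
\[
T(\Pi x,y_1,y_2,y_3)\prec n^{9/4}(d_1d_2)^{1/4}(d_1d_2d_3)^{-1/6}\le n^{9/4},
\]
because $d_3\ge(d_1d_2)^{1/2}$. $\lozenge$

\begin{thebibliography}{99}

\bibitem{AH}Adhikari, A. and J. Huang (2020). Dyson Brownian motion for general
$\beta$ and potential at the edge. \textit{Probab. Theory Related Fields}
\textbf{178} 893--950.

\bibitem{AEKS}Alt, J., Erd\H{o}s, L., Kr\"uger, T. and D. Schr\"oder (2020).
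Correlated random matrices: band rigidity and edge universality.
\textit{Ann. Probab.} \textbf{48} 963--1001.

\bibitem{BZ}Bai, Z. and W. Zhou (2008). Large sample covariance matrices
without independence structures in columns. \textit{Statist. Sinica}
\textbf{18} 425--442.

\bibitem{BCEHK}Bao, Z., Cipolloni, G., Erd\H{o}s, L., Henheik, J. and O.
Kolupaiev (2025). Decorrelation transition in the Wigner minor process.
Preprint.

\bibitem{BX}Bao, Z. and X. Xu (2025). Extreme eigenvalues of log-concave
ensemble. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{61}.
arXiv:2212.11634.

\bibitem{BSS}Batson, J., Spielman, D.A. and N. Srivastava (2012).
Twice-Ramanujan sparsifiers. \textit{SIAM J. Comput.} \textbf{41} 1704--1721.

\bibitem{CT}Chafa\"{\i}, D. and K. Tikhomirov (2018). On the convergence of the
extremal eigenvalues of empirical covariance matrices with dependence.
\textit{Probab. Theory Related Fields} \textbf{170} 847--889.

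\bibitem{Ch}Chatterjee, S. (2006). A generalization of the Lindeberg principle.
\textit{Ann. Probab.} \textbf{34} 2061--2076.

\bibitem{DY}Ding, X. and F. Yang (2018). A necessary and sufficient condition
for edge universality at the largest singular values of covariance matrices.
\textit{Ann. Appl. Probab.} \textbf{28} 1679--1738.

\bibitem{EK}El Karoui, N. (2007). Tracy--Widom limit for the largest eigenvalue
of a large class of complex sample covariance matrices. \textit{Ann. Probab.}
\textbf{35} 663--714.

\bibitem{EYY}Erd\H{o}s, L., Yau, H.-T. and J. Yin (2012). Rigidity of
eigenvalues of generalized Wigner matrices. \textit{Adv. Math.} \textbf{229}
1435--1515.

\bibitem{FMPW}Fan, Z., Ma, R., Paquette, E. and Z. Wang (2026). Anisotropic
local law for non-separable sample covariance matrices. Preprint.

\bibitem{FS}Feldheim, O.N. and S. Sodin (2010). A universality result for the
smallest eigenvalues of certain sample covariance matrices.
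\textit{Geom. Funct. Anal.} \textbf{20} 88--123.

\bibitem{J}Johnstone, I.M. (2001). On the distribution of the largest
eigenvalue in principal components analysis. \textit{Ann. Statist.}
\textbf{29} 295--327.

\bibitem{K}Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices
of convex sets. \textit{Ars Inven. Anal.}, Paper No. 4.

\bibitem{KY}Knowles, A. and J. Yin (2017). Anisotropic local laws for random
matrices. \textit{Probab. Theory Related Fields} \textbf{169} 257--352.

\bibitem{LS}Lee, J.O. and K. Schnelli (2016). Tracy--Widom distribution for the
largest eigenvalue of real sample covariance matrices with general population.
\textit{Ann. Appl. Probab.} \textbf{26} 3786--3839.

\bibitem{MPP}Merlev\`ede, F., Peligrad, C. and M. Peligrad (2015). On the
universality of spectral limit for random matrices with martingale differences
entries. \textit{Random Matrices Theory Appl.} \textbf{4}. arXiv:1306.2048.

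\bibitem{PP}Pajor, A. and L. Pastur (2009). On the limiting empirical measure
of eigenvalues of the sum of rank one matrices with log-concave distribution.
\textit{Studia Math.} \textbf{195} 11--29.

\bibitem{PY}Pillai, N.S. and J. Yin (2014). Universality of covariance
matrices. \textit{Ann. Appl. Probab.} \textbf{24} 935--1001.

\bibitem{SX}Schnelli, K. and Y. Xu (2022). Convergence rate to the Tracy--Widom
laws for the largest eigenvalue of Wigner matrices. \textit{Comm. Math. Phys.}
\textbf{393} 839--907.

\bibitem{So}Soshnikov, A. (2002). A note on universality of the distribution of
the largest eigenvalues in certain sample covariance matrices.
\textit{J. Statist. Phys.} \textbf{108} 1033--1056.

\bibitem{SV}Srivastava, N. and R. Vershynin (2013). Covariance estimation for
distributions with $2+\varepsilon$ moments. \textit{Ann. Probab.} \textbf{41}
3081--3111.

\end{thebibliography}
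\end{document}
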